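# Convergence of graph distances for uniform random subdivisions in arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Start from the unit cube in $\mathbb R^d$, $d\ge2$, and repeatedly cut a uniformly chosen cell into $2^d$ congruent cubes. Let $\mathsf d_n(x,y)$ be the least number of cells needed to connect $x$ to $y$ after $n$ cuts. We prove that there is an exponent $\alpha>0$ such that $n^{-\alpha}\mathsf d_n$ converges almost surely to a random geodesic metric which induces the Euclidean topology. We also prove that shortest chains between fixed points converge. For $d=2$ this settles a conjecture of Benjamini.

## 1 Introduction

Several metrics with randomness at every scale have been constructed as limits of approximating distances. The best known is the Liouville quantum gravity (LQG) metric [DDDF, GM]. Such a construction has two parts. One first finds a normalization under which the approximations are tight and do not collapse, and then shows that there is only one limit. The normalization involves an exponent which is usually unknown, so both parts rest on comparing the model with itself.

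This paper treats an elementary model of this kind, proposed by Benjamini [Be10, Be13]. Cut a square into four squares, pick one of the current squares uniformly at random regardless of its size, cut it into four, and continue. Benjamini conjectured that the number of squares needed to connect two opposite corners, divided by a deterministic function of the number of cuts, has a non-degenerate random limit. He also asked whether the geodesics stabilize.

We prove the conjecture and answer the question affirmatively, in every dimension $d\ge2$. The convergence is almost sure, and the normalization is an exact power.

Our starting point is the method by which Ding, Gwynne and Zhuang [DGZ] proved tightness of exponential metrics for log-correlated Gaussian fields. It replaces planar crossing estimates by a comparison between scales and a zero-one law. Subsection 1.3 explains how we use it and what is added to obtain convergence.

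### 1.1 Definitions and main results

Fix $d\ge2$, and let $\mathbb I=[0,1]^d$ and $\beta=2^d-1$. Let $\mathsf G_0=\{\mathbb I\}$. Obtain $\mathsf G_{n+1}$ from $\mathsf G_n$ by replacing a uniformly chosen member with its $2^d$ closed dyadic children. For $x,y\in\mathbb I$, let $\mathsf d_n(x,y)$ be the least number of members of $\mathsf G_n$ whose union is connected and contains $x$ and $y$.

**Theorem 1.1.** *There are a constant $\alpha=\alpha(d)\in(0,1/\beta]$ and a random metric $\mathsf d$ on $\mathbb I$ such that almost surely*
$$n^{-\alpha}\mathsf d_n\to\mathsf d\quad\text{uniformly on }\mathbb I\times\mathbb I .$$
*Almost surely, $\mathsf d$ is geodesic and induces the Euclidean topology. For $x\ne y$, the random variable $\mathsf d(x,y)$ is not almost surely constant.*

**Theorem 1.2.** *Fix distinct $x,y\in\mathbb I$. Almost surely there is a unique $\mathsf d$-geodesic from $x$ to $y$, and any sequence of unions of cells realizing $\mathsf d_n(x,y)$ converges to it in the Hausdorff distance.*

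### 1.2 Related models

Benjamini and Schramm [BS] studied the metric of a multiplicative cascade on an interval. Khristoforov, Kleptsyn and Triestino [KKT] constructed stationary random metrics on hierarchical graphs. The pieces of a hierarchical graph are glued at terminal vertices, so the distance obeys a recursion for a real random variable. Cubes are glued along whole faces, and there is no such recursion. We know of no earlier proof of tightness with non-degenerate limits for Benjamini's model.

For dyadic subdivisions driven by the Gaussian free field, distances were studied at the level of exponents in [DZZ, GHPR]. Ding and Dunlap [DD] proved tightness for the related Liouville graph distance. Scaling limits of graph distances with an unknown exponent have been obtained for critical long-range percolation [DFH] and for critical planar percolation [DMMY]. Bäumler and Hutchcroft [BH] study distance exponents for self-similar quotients of the line.

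### 1.3 Outline

#### 1.3.1 Comparison to earlier arguments

We take three ideas from [DGZ, Sections 5 and 6].

1. Normalize by a large distance instead of a crossing distance, so that upper bounds come first.
2. Prove non-degeneracy by chaining symmetric copies and by a zero-one law. The law holds because the vanishing of a limiting distance does not depend on the coarse randomness. It is remarked in [DGZ] that Kolmogorov's law would suffice if the limit were a function of the environment. Here a martingale estimate in the style of Kesten [Ke] gives this measurability.
3. Show that adding the fine scales multiplies all long distances by comparable factors.

The comparison needs a different proof in our model, since adjacent cells can have arbitrarily different sizes. We use a deterministic bound on how much the sizes can oscillate along a chain with no shortcuts.

For convergence we improve the constants in a bi-Lipschitz comparison, following the strategy of Gwynne and Miller [GM]. The improvement comes from a resampling argument of van den Berg–Kesten type [BK]. We apply it to expected distances, viewed as functions of the initial subdivision. The Markov property then carries each comparison forward in time with the same constant, which leads to the exact power law.

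#### 1.3.2 Detailed outline

Section 2 embeds the model in continuous time and collects basic estimates. Section 3 proves equicontinuity and non-degeneracy along an unbounded set of times. Section 4 compares distances at different times and extends these bounds to all times. Section 5 shows that geodesics often pass through a fixed pattern, in which their length is nearly deterministic. Section 6 uses the pattern to prove the theorems. Section 7 lists open problems.

## 2 Preliminaries

### 2.1 Basic notation

All Euclidean distances and diameters refer to the $\ell^\infty$ norm $|\cdot|$. The letters $c,C$ denote positive constants whose values may vary, while numbered constants are fixed. They depend only on $d$ unless stated otherwise.

A *dyadic cube* of *level* $k\in\mathbb Z$ is a set $S=2^{-k}(z+\mathbb I)$ with $z\in\mathbb Z^d$. Its side is $\ell(S)=2^{-k}$. We often use that
$$\text{disjoint dyadic cubes $S,S'$ are at distance at least }\min(\ell(S),\ell(S')).\tag{2.1}$$

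A *tiling* is a finite family of dyadic cubes, called *cells*, with disjoint interiors and whose union is a box. The *depth* $h(\mathcal T)$ of a tiling of $\mathbb I$ is one plus its largest level. Such a tiling has at most $2^{dh(\mathcal T)}$ cells.

A *chain* of length $n$ is a sequence of $n$ cells in which consecutive cells intersect. A *curve of the chain* is a polygonal curve which passes through its cells in order, using one segment in each. Let $D^{\mathcal T}(A,B)$ be the least length of a chain whose first cell meets $A$ and whose last cell meets $B$. A minimizing chain is a *geodesic*. On points, $D^{\mathcal T}$ satisfies the triangle inequality. It increases when $\mathcal T$ is refined or restricted to a smaller box.

We use two forms of Rosenthal's inequality [Ro] for independent $\xi_1,\dots,\xi_n$ and $p\ge2$:

- if the $\xi_i$ are non-negative, then $\mathbb E(\sum\xi_i)^p\le C_p\big(\sum\mathbb E\xi_i^p+(\sum\mathbb E\xi_i)^p\big)$;
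- if they are centered, then $\mathbb E|\sum\xi_i|^p\le C_pn^{p/2}\max_i\mathbb E|\xi_i|^p$.

### 2.2 The process in continuous time

Give each dyadic cube an independent Poisson clock of rate one, and let $\mathcal F_t$ be generated by the clocks up to time $t$. Starting from a tiling $\mathcal T$, split each cell when its clock rings. Call the result $\mathcal T_t$, and put $D_t^{\mathcal T}=D^{\mathcal T_t}$.

Distinct cells evolve independently, as scaled copies of one process. If $\mathcal T'$ refines $\mathcal T$, then $\mathcal T'_t$ refines $\mathcal T_t$. The *lifetimes* of the cubes, from creation to splitting, are independent standard exponential variables, and they determine the process.

When $\mathcal T=\{\mathbb I\}$ we write $G_t$ and $D_t$. The jump chain of $G_t$ is $\mathsf G_n$. The number $N_t$ of cells of $G_t$ is a Markov branching process. It has moments of all orders and mean $e^{\beta t}$, and $e^{-\beta t}N_t$ converges almost surely to a positive variable $W$ of mean one [AN, Chapter III].

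Fix $\eta=1/(8d+8)$ and $p=2\beta/\eta$, so that $p>4d$. Define
$$X_t=\max_{x,y}D_t(x,y),\qquad \Lambda(t)=\|X_t\|_{L^p},\qquad \omega_t(\rho)=\max_{|x-y|\le\rho}D_t(x,y).$$
The function $\Lambda$ is continuous and non-decreasing. Write $X_t^S$ for the copy of $X_t$ obtained by evolving a cell $S$ for time $t$. Summing these variables along a geodesic of $\mathcal T$, or over all cells of $G_u$, gives
$$\|D_s^{\mathcal T}(A,B)\|_{L^p}\le\Lambda(s)D^{\mathcal T}(A,B),\qquad\Lambda(u+s)\le\|N_u\|_{L^p}\Lambda(s).\tag{2.2}$$

**Lemma 2.1.**

*(a) With probability at least $1-e^{-t/4}$, every cell of $G_t$ has side at most $2e^{-2\eta t}$. Hence $a(t):=\mathbb ED_t(\mathbf 0,\mathbf 1)\ge ce^{2\eta t}$, where $\mathbf 0,\mathbf 1$ are opposite corners of $\mathbb I$.*

*(b) We have $\mathbb Eh(G_t)\le C(1+t)$. There is $C_1\ge1$ such that, if $h(\mathcal T)\le h$ and $t\le h$, then $\mathbb P[h(\mathcal T_t)>C_1h]\le2^{-4dh}$.*

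*Proof.* A cube $k$ levels below an initial cell is created at a time $\sigma_k$ which is a sum of $k$ lifetimes. Exponential moments give
$$\mathbb P[\sigma_k>t]\le2^ke^{-t/2},\qquad \mathbb P[\sigma_k\le t]\le 2^{-(d+1)k}e^{2^{d+1}t}.$$
Each initial cell has $2^{dk}$ such descendants. A union bound with $k=\lfloor2\eta t/\log2\rfloor$ gives (a). Another gives $\mathbb P[h(\mathcal T_t)\ge h(\mathcal T)+k]\le2^{dh(\mathcal T)-k}e^{2^{d+1}t}$, which implies (b). ∎

### 2.3 Concentration

Put $\Sigma(s)=2^d\int_0^s\Lambda(r)\,dr$.

**Lemma 2.2.** *Let $Y_s=D_s^{\mathcal T}(A,B)$ for any tiling $\mathcal T$ and any non-empty subsets $A,B$ of its box. For $0\le u\le s$ and $\lambda>0$,*
$$\mathbb E\big(Y_s-\mathbb E[Y_s\mid\mathcal F_u]\big)^2\le\Sigma(s-u)\,\mathbb EY_s,\tag{2.3}$$
$$\mathbb Ee^{-\lambda Y_s}\le\exp\Big(-\frac{\lambda\,\mathbb EY_s}{1+\lambda\Sigma(s)}\Big).\tag{2.4}$$
*Moreover $\frac{d}{ds}\mathbb EY_s\le\mathbb EY_s$.*

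*Proof.* Let $f_r(\mathcal T)=\mathbb ED_r^{\mathcal T}(A,B)$. Let $\Delta_Sf$ be the change in $f$ when the cell $S$ is split, so that the generator is $\mathcal L=\sum_S\Delta_S$. The moment bounds on $N_t$ justify the use of Kolmogorov's equations and Dynkin's formula below.

Fix a geodesic of $\mathcal T$. Splitting one of its cells adds at most one to the distance, since any two children of a cube intersect. Splitting another cell adds nothing. Thus $\mathcal Lf_0\le f_0$. Since $\mathcal L$ commutes with the semigroup, $\partial_rf_r=\mathcal Lf_r\le f_r$.

Splitting $S$ at time zero affects the evolution only inside $S$. Reroute a geodesic at time $r$ between its first and last cells in $S$, through the evolved children of $S$. This gives $0\le\Delta_Sf_r\le2^d\Lambda(r)$, and therefore
$$\sum_S(\Delta_Sf_r)^2\le2^d\Lambda(r)f_r .$$
The left side, at $r=s-v$ and at the tiling $\mathcal T_v$, is the rate of quadratic variation of the martingale $f_{s-v}(\mathcal T_v)$. Integrating over $v\in[u,s]$ proves (2.3).

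Let $\phi(v)=(\lambda^{-1}+\Sigma(s-v))^{-1}$, so that $\phi'=2^d\Lambda(s-v)\phi^2$. Since $e^{-z}-1\le-z+z^2/2$ for $z\ge0$, we get $(\partial_v+\mathcal L)e^{-\phi(v)f_{s-v}}\le0$. So $e^{-\phi(v)f_{s-v}(\mathcal T_v)}$ is a supermartingale, which proves (2.4). ∎

### 2.4 Taut chains and skeletons

A chain $S_1,\dots,S_L$ is *taut* if $S_i\cap S_j=\emptyset$ whenever $|i-j|\ge2$. Write $k_i$ for the level of $S_i$. Although a cell can have arbitrarily many neighbors, there are only exponentially many taut chains.

**Lemma 2.3.** *Let $\mathcal T$ be a tiling of $\mathbb I$ and let $L\ge h(\mathcal T)$. Every taut chain of length $L$ satisfies $\sum_i|k_{i+1}-k_i|\le4L$. There are at most $C_2^L$ such chains.*

*Proof.* Let $n_k$ be the number of maximal runs of cells of level greater than $k$ which contain neither end of the chain. Such a run joins two disjoint cells of level at most $k$. By (2.1), its sides add up to at least $2^{-k}$. Hence
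$$\sum_kn_k\le\sum_i\sum_{k<k_i}2^{k-k_i}\le L .$$
The sequence $(k_i)$ crosses $k+\frac12$ at most $2n_k+2$ times, and only if $0\le k<h(\mathcal T)$. Its total variation is thus at most $2L+2h(\mathcal T)\le4L$.

There are at most $2^{dL}$ choices for $S_1$ and at most $2^{5L}$ choices for the gaps $j_i=|k_{i+1}-k_i|$. Given $S_i$ and $j_i$, there are at most $2\cdot3^d2^{dj_i}$ choices for $S_{i+1}$. Multiplying these bounds proves the second claim. ∎

Let $\pi=(F_1,\dots,F_n)$ be a chain in a refinement of $\mathcal T$. A cell $S\in\mathcal T$ is *used* at index $m$ if $F_m\subset S$. Define the *skeleton* $S_1,\dots,S_L$ of $\pi$ as follows, writing $\tau_i$ for the last index at which $S_i$ is used. Let $S_1$ be the cell containing $F_1$. While $\tau_i<n$, let $S_{i+1}$ be the cell which is used last among the cells of $\mathcal T$ meeting $S_i$.

Since $F_{\tau_i+1}$ meets $S_i$, the $\tau_i$ increase strictly. By construction,
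$$\text{no cell meeting $S_i$ is used after index }\tau_{i+1}.\tag{2.5}$$
So the skeleton is taut. If $\pi$ joins $x$ to $y$, then $L\ge D^{\mathcal T}(x,y)$.

## 3 Bounds for distances at regular times

Call a time $s$ *regular* if
$$\Lambda(s-u)\le e^{-\eta u}\Lambda(s)\quad\text{for all }u\in[0,s].$$
The regular times form a closed set containing $0$. This set is unbounded, because $e^{-\eta t}\Lambda(t)\to\infty$ by Lemma 2.1. In this section we show that at regular times all macroscopic distances are of order $\Lambda(s)$.

Let $\mathcal U$ be the tiling of $U=[-1,2]^d$ by unit cubes.

**Proposition 3.1.** *For all $\rho,q>0$ there is $\delta>0$ such that, for every regular $s$,*
$$\mathbb P\big[D_s^{\mathcal U}(x,y)>\delta\Lambda(s)\text{ for all }x,y\in U\text{ with }|x-y|\ge\rho\big]\ge1-q .$$

### 3.1 Equicontinuity

**Lemma 3.2.** *For regular $s$ we have $\mathbb EX_s\ge c\Lambda(s)$. Moreover, with $s$ ranging over regular times,*
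$$\lim_{\rho\to0}\limsup_{s\to\infty}\frac{\mathbb E\omega_s(\rho)}{\Lambda(s)}=0.\tag{3.1}$$

*Proof.* For $u\le s$ we have $X_s\le\sum_{S\in G_u}X^S_{s-u}$. Rosenthal's inequality, applied conditionally on $G_u$, gives
$$\Lambda(s)^p\le C_pe^{(\beta-p\eta)u}\Lambda(s)^p+C_p\,\mathbb E[N_u^p]\,(\mathbb EX_s)^p .$$
Fix $u$ so that the first term is at most $\Lambda(s)^p/2$. This proves the first claim for $s\ge u$. For $s<u$ it follows from $X_s\ge1$.

If all cells of $G_u$ have side greater than $\rho$, then (2.1) gives $\omega_s(\rho)\le2\max_{S\in G_u}X^S_{s-u}$. The $L^p$ norm of this maximum is at most $e^{\beta u/p}\Lambda(s-u)\le e^{-\eta u/2}\Lambda(s)$. Hence
$$\frac{\mathbb E\omega_s(\rho)}{\Lambda(s)}\le2e^{-\eta u/2}+\mathbb P[G_u\text{ has a cell of side at most }\rho]^{1/2}.$$
Let $s\to\infty$, then $\rho\to0$, then $u\to\infty$. ∎

The bound (3.1) also holds for $D_s^{\mathcal U}$. Indeed, two points of $U$ at distance $\rho<1$ lie in unit cubes which share a point within $\rho$ of both.

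### 3.2 A zero-one law

**Lemma 3.3.** *Every sequence of regular times tending to infinity has a subsequence $(s_n)$ with the following property. If $A,B\subset U$ are finite unions of faces of dyadic cubes, then $D_{s_n}^{\mathcal U}(A,B)/\Lambda(s_n)$ converges in $L^2$ to a variable $Y(A,B)$, and $\mathbb P[Y(A,B)=0]\in\{0,1\}$.*

*Proof.* Write $Y_s=D_s^{\mathcal U}(A,B)$. For integer $u$, the variable $\mathbb E[Y_s\mid\mathcal F_u]/\Lambda(s)$ is a function of $\mathcal U_u$, which takes countably many values. By (2.2) it is at most the number of cells of $\mathcal U_u$. A diagonal argument makes it converge in $L^2$ for all $u,A,B$.

By (2.3) and regularity, its $L^2$ distance from $Y_s/\Lambda(s)$ is at most $Ce^{-\eta u/2}$. Thus $Y_{s_n}/\Lambda(s_n)$ converges in $L^2$ to a function $Y$ of the lifetimes.

Resample the lifetimes of all cubes of level at most $k$, and mark the resulting quantities with a prime. Let $R$ be the sum of the old and new lifetimes of these cubes. No splitting time moves by more than $R$, so $Y'_s\le Y_{s+R}$. By (2.2), $\mathbb E[Y_{s+r}\mid\mathcal F_s]\le\Lambda(r)Y_s$. Therefore, for all $s,r,z>0$,
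$$\mathbb P[Y'_s>zY_s]\le\mathbb P[R>r]+\Lambda(r)/z .$$
It follows that $\mathbb P[Y=0,\,Y'>0]=0$. By symmetry, the events $\{Y=0\}$ and $\{Y'=0\}$ agree almost surely. So $\{Y=0\}$ is independent of the lifetimes of level at most $k$, for every $k$, and has probability zero or one. ∎

*Proof of Proposition 3.1.* Suppose the claim fails for some $\rho,q$. Then it fails with $\delta=1/n$ at regular times $s_n$, which must tend to infinity. Pass to a subsequence as in Lemma 3.3. Call a pair of points *null* for a tiling $\mathcal T$ if their expected $D_{s_n}^{\mathcal T}$-distance is $o(\Lambda(s_n))$.

*Step 1: A deterministic null pair.* Fix $m\ge0$ with $2^{-m}\le\rho/2$. A chain joining points at distance at least $\rho$ meets two consecutive parallel hyperplanes $H,H'$ of the grid $2^{-m}\mathbb Z^d$. For one such pair, $Y(H\cap U,H'\cap U)=0$ with positive probability, and hence almost surely.

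Subdivide both sets repeatedly into dyadic faces, applying the zero-one law each time. We obtain deterministic nested faces $A_j\subset H$ and $B_j\subset H'$, shrinking to points $a$ and $a'$, with $Y(A_j,B_j)=0$ almost surely. By (3.1), the pair $(a,a')$ is null for $\mathcal U$.

Let $\mathcal U'$ be the tiling of $U$ by cubes of level $m$. The Markov property and (2.2) give
$$\mathbb P[\mathcal U_1=\mathcal U']\;\mathbb ED_s^{\mathcal U'}(a,a')\le\mathbb ED_{s+1}^{\mathcal U}(a,a')\le\Lambda(1)\,\mathbb ED_s^{\mathcal U}(a,a').$$
So $(a,a')$ is also null for $\mathcal U'$.

*Step 2: Chaining symmetric copies.* Reflection in $H'$ fixes $a'$ and moves $a$ by $2^{1-m}$ along a coordinate axis. Reflected and translated copies of $(\mathcal U',a,a')$ can therefore be joined end to end along that axis. Permuting coordinates gives the same for every axis.

Let $x,y$ be interior points of $\mathbb I$ on a line parallel to an axis. For large $k$, scale the copies by $2^{m-k}$ and place them in the tiling of $\mathbb I$ by cubes of level $k$. This yields a null pair for that tiling within $C2^{m-k}$ of $(x,y)$. By monotonicity the same pair is null for $\{\mathbb I\}$.

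Letting $k\to\infty$ and using (3.1), we find that $(x,y)$ is null for $\{\mathbb I\}$. By the triangle inequality, all pairs of interior points are null. A further use of (3.1) gives $\mathbb EX_{s_n}=o(\Lambda(s_n))$, contradicting Lemma 3.2. ∎

## 4 Comparison between different times

By (2.2), evolving a tiling for time $s$ multiplies expected distances by at most $\Lambda(s)$. In this section we prove a matching lower bound, uniformly in the tiling, and deduce that $\Lambda$ grows exponentially up to constants. Let $C_0=2^d+3$.

**Proposition 4.1.** *There are constants $J,c_2,\delta_0>0$ such that the following holds for every tiling $\mathcal T$ of $\mathbb I$ and every regular $s$. With probability at least $1-e^{-h(\mathcal T)}$, every chain of $\mathcal T_s$ whose skeleton in $\mathcal T$ has length $L\ge C_0h(\mathcal T)$ has at least $c_2L$ indices $i$ with*
$$|k_{i+1}-k_i|\le J\quad\text{and}\quad\tau_{i+1}-\tau_i\ge\delta_0\Lambda(s).$$

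We call such a pair $\{S_i,S_{i+1}\}$ a *slow step*.

### 4.1 Proof of Proposition 4.1

A chain can pass a small cell cheaply by running through a much larger neighbor. We first find many places where it does not do so. We then show that the costs at these places are controlled by independent events.

*Step 1: Crossings which avoid large cells.* Let $J=16C_0$. Cut the skeleton into disjoint windows of $C_0$ consecutive cells. There are at least $L/(2C_0)$ windows. By Lemma 2.3, in at least $L/(4C_0)$ of them the levels have total variation at most $J$. Fix such a window.

Call a cell of $\mathcal T$ *large* if its side is at least $2^J$ times the largest side in the window. This threshold exceeds the diameter of the union of the window, so at most $2^d$ large cells meet that union. The last use of each lies in $(\tau_j,\tau_{j+1}]$ for at most one $j$. By (2.5), one of the first $2^d+1$ indices $j$ of the window therefore has the property that no large cell meeting $S_j$ is used after $\tau_j$.

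Put $r_j=2^{-J}\ell(S_j)$. By tautness and (2.1), $S_{j+2}$ is at distance at least $r_j$ from $S_j$. Follow a curve of $F_{\tau_j},\dots,F_{\tau_{j+2}}$ until it has moved a distance $r_j/2$, and call this piece $\gamma_j$. By (2.1), a large cell meeting $\gamma_j$ also meets $S_j$. So the cells traversed by $\gamma_j$ lie in cells of $\mathcal T$ of side at most $4^J\ell(S_j)$.

Let $\mathcal R^j$ consist of the dyadic cube of side $4^J\ell(S_j)$ containing $S_j$ and its $3^d-1$ neighbors, and let $R_j$ be their union. Evolve $\mathcal R^j$ with the same clocks. By monotonicity,
$$\gamma_j\text{ is covered by at most }\tau_{j+2}-\tau_j+1\text{ cells of }\mathcal R_s^j.\tag{4.1}$$
Let $\mathcal I$ be the set of these indices $j$, one for each window with small variation.

*Step 2: Removing overlaps.* Fix a taut chain of length $L$ and any set $\mathcal I$ of at least $L/(4C_0)$ indices. Let $R_j^*$ be the box concentric with $R_j$ and of twice the side. Sorting the levels modulo a large constant and then thinning, we can choose $\mathcal I'\subset\mathcal I$ by a fixed rule, with $|\mathcal I'|\ge cL$, so that for distinct $j,l\in\mathcal I'$:

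- if $k_l=k_j$, then $R_l^*\cap R_j^*=\emptyset$;
- if $k_l>k_j$, then $\operatorname{diam}R_l^*\le r_j/100$.

Let the *parent* of $l\in\mathcal I'$ be the index $j\in\mathcal I'$ of largest level such that $k_j<k_l$ and $R_l^*\subset R_j^*$, if there is one. This makes $\mathcal I'$ a forest. At least half of its vertices have at most one child. Call the set of these $\mathcal I''$. For $j\in\mathcal I''$, let $O_j=R_l^*$ if $j$ has a child $l$, and let $O_j=\emptyset$ otherwise.

We claim that if $j,l\in\mathcal I''$, $k_l>k_j$ and $R_l\cap R_j\ne\emptyset$, then $R_l\subset O_j$. Let $l'$ be $l$ or an ancestor of $l$, with $k_{l'}>k_j$. The box $R_{l'}^*$ is small and meets $R_j$, so it lies in $R_j^*$. Thus $l'$ has a parent of level at least $k_j$, and that parent is $j$ if its level equals $k_j$. So $l$ descends from $j$, and the claim follows.

*Step 3: A Peierls estimate.* For $j\in\mathcal I''$, let $\mathcal B_j$ be the event that some curve in $R_j\setminus O_j$ of diameter at least $r_j/10$ is covered by at most $\delta\Lambda(s)$ cells of $\mathcal R_s^j$. This event depends only on the clocks of cubes contained in $R_j$ and not contained in $O_j$. By Step 2, the events $\mathcal B_j$ are independent. By Proposition 3.1 and scaling, each has probability at most $q$, where $q\to0$ as $\delta\to0$.

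Take a union bound over $L\ge C_0h(\mathcal T)$, over taut chains and over $\mathcal I$. The probability that, for some choice, at least half of the events $\mathcal B_j$ occur is at most
$$\sum_{L\ge C_0h(\mathcal T)}(4C_2)^Lq^{cL}.$$
For small $\delta$ this is at most $e^{-h(\mathcal T)}$.

One endpoint of $\gamma_j$ is at distance more than $r_j/5$ from $O_j$. So $\gamma_j$ has a piece of diameter at least $r_j/10$ in $R_j\setminus O_j$. If $\mathcal B_j$ fails, (4.1) gives $\tau_{j+2}-\tau_j+1>\delta\Lambda(s)$. Then one of the two steps following $j$ is slow, with $\delta_0=\delta/3$. Different $j$ lie in different windows, so these slow steps are distinct. ∎

### 4.2 Existence of an exponent

**Proposition 4.2.** *There is $\theta\in[2\eta,1]$ such that $a(t)$ and $\Lambda(t)$ both lie between $ce^{\theta t}$ and $Ce^{\theta t}$. Proposition 3.1, the bound (3.1) and Proposition 4.1 hold at all times, regular or not.*

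*Proof.* For regular $s$, Proposition 4.1 gives
$$\mathbb ED_s^{\mathcal T}(x,y)\ge c\Lambda(s)\big(D^{\mathcal T}(x,y)-C_0h(\mathcal T)\big).\tag{4.2}$$
Taking $\mathcal T=G_u$ and using Lemma 2.1(b), we get
$$\Lambda(u+s)\ge a(u+s)\ge c\Lambda(s)\big(a(u)-C(1+u)\big).\tag{4.3}$$
Since $a(u)\ge ce^{2\eta u}$, there is a constant $u_0$ such that $\Lambda(u_0+s)>e^{\eta u_0}\Lambda(s)$ for all regular $s$. The maximum of $e^{-\eta t}\Lambda(t)$ on $[0,s+u_0]$ is then attained at a regular time in $(s,s+u_0]$.

So every time lies between two regular times at most $u_0$ apart. By (2.2), $\Lambda$ changes by a bounded factor between them. Monotonicity extends Proposition 3.1 and (3.1) to all times. The proof of Proposition 4.1 used regularity only through Proposition 3.1, so it extends as well, together with (4.2) and (4.3).

Proposition 3.1 now gives $c\Lambda\le a\le\Lambda$. By (2.2), (4.3) and monotonicity,
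$$c\,a(u)a(s)\le a(u+s)\le C\,a(u)a(s).$$
Fekete's lemma, applied to both inequalities, gives $ce^{\theta t}\le a(t)\le Ce^{\theta t}$ for some $\theta$. Finally, $\theta\ge2\eta$ by Lemma 2.1, and $\theta\le1$ by the last claim of Lemma 2.2. ∎

From now on we write $e^{\theta s}$ in place of $\Lambda(s)$ in Proposition 4.1, adjusting $\delta_0$. Define
$$\mu_s^{\mathcal T}(x,y)=e^{-\theta s}\,\mathbb ED_s^{\mathcal T}(x,y).$$
This function satisfies the triangle inequality. By (2.2), (4.2) and the Markov property, every tiling of $\mathbb I$ satisfies
$$c\big(D^{\mathcal T}-C_0h(\mathcal T)\big)\le\mu_s^{\mathcal T}\le CD^{\mathcal T},\qquad\mu_{t+s}^{\mathcal T}=e^{-\theta t}\,\mathbb E\mu_s^{\mathcal T_t}.\tag{4.4}$$

## 5 Forcing geodesics through a pattern

In this section we show that a geodesic contains many segments whose costs at two different times can be compared precisely.

**Proposition 5.1.** *There are constants $c_3,C_3>0$ such that, for each sufficiently small $\varepsilon>0$, there are $M\ge1/\varepsilon$, $u\le C_3\log(1/\varepsilon)$ and a function $\nu:[0,\infty)\to[c_3,C_3]$ with the following property.*

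*Let $\mathcal T$ be a tiling of $\mathbb I$, let $x,y\in\mathbb I$ and let $s,s'\ge0$. Let $\pi$ be a geodesic from $x$ to $y$ in $\mathcal T_{u+s}$, chosen by a fixed rule. Call $S\in\mathcal T$ marked if $\pi$ has a subchain inside $S$, of length at least $(\nu(s)-\varepsilon)Me^{\theta s}$, whose two end cells contain points $a,a'$ with*
$$D_{u+s'}^{\mathcal T}(a,a')\le(\nu(s')+\varepsilon)Me^{\theta s'}.$$
*Then the number $Z$ of marked cells satisfies*
$$\mathbb EZ\ge\exp(-\varepsilon^{-C_3})\big(D^{\mathcal T}(x,y)-C_0h(\mathcal T)\big).$$

### 5.1 The pattern

The pattern is a grid of identical streets, separated by much smaller cells. We describe it in $\mathbb I$ and transfer it to other cells by scaling.

Let $\rho_0\gg\rho_1$ be small powers of two, independent of $\varepsilon$ and chosen in Lemma 5.2. Let $M$ be the power of two in $[\varepsilon^{-3},2\varepsilon^{-3})$, and put
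$$\rho_2=\rho_1/M,\qquad\rho_3=\rho_1/M^4,\qquad u=\eta^{-1}\log(1/\rho_3).$$

Let $V=[\rho_0,1-\rho_0]^d$. Let $\Gamma$ be the union of the edges of $\rho_1\mathbb Z^d$ contained in $[\rho_0+\rho_1,1-\rho_0-\rho_1]^d$. A *street cell* is a dyadic cube of side $\rho_2$ meeting $\Gamma$. There are $O(M)$ street cells, where implicit constants in this section may depend on $\rho_1$.

Let $\mathcal P$ be the tiling of $\mathbb I$ made of the street cells and of cubes of side $\rho_3$ elsewhere. Let $\mathcal Q$ be the tiling of $\mathbb I$ by cubes of side $\rho_3$.

For an edge $e$ of $\Gamma$, let $B_e$ be the box whose axis is the middle three quarters of $e$ and whose other sides have length $\rho_1/4$. Let $\mathcal P^e$ be the restriction of $\mathcal P$ to $B_e$. Let $x_e,y_e$ be the points one quarter and three quarters of the way along $e$. The triples $(\mathcal P^e,x_e,y_e)$ are congruent, so
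$$\nu(r):=M^{-1}e^{-\theta r}\,\mathbb ED_r^{\mathcal P^e}(x_e,y_e)$$
does not depend on $e$. By (2.2), $\nu\le C$. Since $\mathcal P^e$ refines part of a uniform tiling of a cube by $M^d$ cells, (4.4) gives $\nu\ge c$ for small $\varepsilon$.

In the rest of this section, $\mathcal P$, $\mathcal Q$ and their cells are evolved with the clocks after time $u$. Put $g=\delta_0e^{\theta(u+s)}$. The cell $\mathbb I$ is *good* if the following conditions hold.

**(G1)** $\omega_{u+s}(\rho_0)\le g/10$.

**(G2)** For $r\in\{s,s'\}$, every edge $e$ and every street cell $Q$,
$$\big|D_r^{\mathcal P^e}(x_e,y_e)-\nu(r)Me^{\theta r}\big|\le\tfrac\varepsilon2Me^{\theta r},\qquad X_r^Q\le\tfrac\varepsilon8Me^{\theta r}.$$

**(G3)** Any two points of $V$ are joined inside $V$ by a chain of $\mathcal P_s$ of length at most $C_4\rho_1\rho_3^{-1}e^{\theta s}$.

**(G4)** $D_s^{\mathcal Q}(a,a')\ge c_4|a-a'|\rho_3^{-1}e^{\theta s}$ whenever $|a-a'|\ge\rho_2$.

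**(G5)** $G_u$ refines $\mathcal Q$ and has at most $e^{2\beta u}$ cells.

Define goodness for the cells of $\mathcal T$ by scaling. These events are independent for distinct cells.

**Lemma 5.2.** *There are constants $c_4,C_4$ with the following property. For each $q>0$ we can choose $\rho_0$ and $\rho_1\le\rho_0/16$, with $2C_4\rho_1<c_4\rho_0/8$, so that a cell is good with probability at least $1-q$ for all small $\varepsilon$ and all $s,s'$.*

*Proof.* By (3.1), we can choose $\rho_0$ so that (G1) fails with probability at most $q/2$ once $u$ is large. We check that the other conditions hold with probability tending to one as $\varepsilon\to0$, for any fixed $\rho_0,\rho_1$ and with $c_4,C_4$ independent of them.

By (2.3), $D_r^{\mathcal P^e}(x_e,y_e)$ has variance at most $CMe^{2\theta r}$. So (G2) fails with probability $O\big(\varepsilon^{-2}M^{-1}+M(\varepsilon M)^{-p}\big)=O(\varepsilon)$.

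Every point of $V$ is within $2\rho_1$ of $\Gamma$. So for small $\varepsilon, any two cells of $\mathcal P$ in $V$ are joined inside $V$ by a chain of at most $n=C\rho_1/\rho_3=CM^4$ distinct cells. Fix one chain for each of the $O(M^{8d})$ pairs. By Rosenthal's inequality, the sum of the $X_s^Q$ along it exceeds $2n\Lambda(s)$ with probability $O(M^{-2p})$. Since $p>4d$, this gives (G3).

Condition (G4) follows from Proposition 4.1 applied to $\mathcal Q$. Indeed, $h(\mathcal Q)$ is of order $\log M$, while the relevant skeletons have length at least $|a-a'|/\rho_3\ge M^3$.

Condition (G5) follows from Lemma 2.1(a) and Markov's inequality. ∎

### 5.2 Inserting the pattern

Let $S,S'\in\mathcal T$ be good. Define the *modified configuration* by replacing $\mathcal T_u$ with $\mathcal P$ inside the copies of $V$ in $S$ and $S'$. The rest of $\mathcal T_u$ and all clocks after time $u$ are unchanged. By (G5), this coarsens the tiling. Conditions (G2)–(G4) are unaffected.

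**Lemma 5.3.** *Let $\varepsilon$ be small. If $S,S'$ are good and form a slow step of $\pi$, then $S$ or $S'$ is marked in the modified configuration.*

*Proof.* Let $n$ be the length of $\pi$, and let $\pi'$ be the geodesic in the modified configuration.

*Step 1: The new geodesic makes substantial use of the pattern.* Since $e^{\theta u}\ge\rho_3^{-2}$, the bound in (G3) is at most $g/10$, and $g\ge10$. Any two points of $S$ are now at distance at most $3g/10$: use (G1) to reach $V$ from each, and (G3) to cross $V$. The same holds in $S'$, which meets $S$. The slow step had length at least $g$. Hence $\pi'$ has length at most
$$n+1-g+6g/10\le n-3g/10 .$$

Suppose that in each of the two copies of $V$, the cells of $\pi'$ have a union of diameter at most $\rho_0$, in the units of that copy. By (G1), we can replace the part of $\pi'$ from its first to its last cell in the first copy by an original chain of length at most $g/10$. We then do the same for the second copy. The result is an original chain from $x$ to $y$ of length less than $n$, which is impossible.

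So in one of the two cells, say $S$, the cells of $\pi'$ in $V$ contain points $z_0,z_1$ with $|z_0-z_1|>\rho_0$. From here on we rescale $S$ to $\mathbb I$.

*Step 2: It visits the streets twice.* Since $\pi'$ is a geodesic, (G3) shows that its subchain between $z_0$ and $z_1$ has length at most $2C_4\rho_1\rho_3^{-1}e^{\theta s}$. Follow a curve of this subchain from $z_0$ until it has moved a distance $\rho_0/2$. This piece stays in the interior of $S$. A *visit* is a time at which the curve traverses a cell of $\pi'$ contained in a street cell.

Outside the street cells, the modified tiling of $S$ at time $u+s$ refines $\mathcal Q_s$. By (G4),
$$\text{a piece of diameter $\rho\ge\rho_2$ with no visit uses at least }c_4\rho\rho_3^{-1}e^{\theta s}\text{ cells}.\tag{5.1}$$
Since $2C_4\rho_1<c_4\rho_0/8$, every piece of diameter at least $\rho_0/8$ contains a visit. So there is a visit within $\rho_0/8$ of $z_0$, and another at distance at least $3\rho_0/8$ from $z_0$. These two visits are at least $\rho_0/4\ge4\rho_1$ apart. Let $\gamma$ be the piece of the curve between them.

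*Step 3: It follows a street.* Summing the bounds on $X_s^Q$ in (G2) shows that any two points in street cells are at distance at most $M^2e^{\theta s}$. So $\gamma$ uses at most $M^2e^{\theta s}+2<c_4M^3e^{\theta s}$ cells. By (5.1), its pieces between consecutive visits have diameter less than $\rho_2$. In particular, $\gamma$ stays within $2\rho_2$ of $\Gamma$.

Removing the interiors of the boxes $B_e$ from this neighborhood of $\Gamma$ leaves one component near each vertex. Since $\gamma$ moves by at least $4\rho_1$, it meets two of these components. It therefore crosses some $B_e$ from one end to the other.

This crossing has visits at points $a,a'$ whose projections on $e$ are within $\rho_2$ of $x_e$ and $y_e$, respectively. The subchain of $\pi'$ between these visits lies in $B_e$. Two street cells join $a$ to $x_e$, and two join $a'$ to $y_e$. By (G2), for $r\in\{s,s'\}$,
$$\big|D_r^{\mathcal P^e}(a,a')-\nu(r)Me^{\theta r}\big|\le\varepsilon Me^{\theta r}.$$
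The lower bound for $r=s$ and the upper bound for $r=s'$ show that $S$ is marked. ∎

*Proof of Proposition 5.1.* We may assume that $D^{\mathcal T}(x,y)\ge C_0h(\mathcal T)$. Choose $q$ in Lemma 5.2 so that $\sum_{L\ge1}(2C_2)^Lq^{c_2L/4}\le1/10$. By Lemma 2.3, with probability at least $9/10$, every taut chain of length $L\ge h(\mathcal T)$ has at most $c_2L/4$ cells which are not good.

Let $\mathcal E$ be the set of pairs of intersecting cells of $\mathcal T$ whose levels differ by at most $J$. Each cell belongs to at most $C$ such pairs. Let $A_{S,S'}$ be the event that $S,S'$ are good and form a slow step of $\pi$. By Proposition 4.1 at time $u+s$,
$$\sum_{\{S,S'\}\in\mathcal E}\mathbb P[A_{S,S'}]\ge cD^{\mathcal T}(x,y).$$

Put $m=\lceil e^{2\beta u}\rceil\le\varepsilon^{-C}$. At most $C^m$ tilings of a cell have at most $m$ cells. Each of them occurs at time $u$ with probability at least $p_0=(2m)^{-m}e^{-um}$. Indeed, it suffices that its split cubes have lifetimes at most $1/m$ and its cells have lifetimes greater than $u$.

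The restrictions of $\mathcal T_u$ to different cells of $\mathcal T$ are independent of each other and of the clocks after time $u$. Condition on the restrictions to $S$ and $S'$, apply Lemma 5.3, and sum over their possible values. This gives
$$\mathbb P[A_{S,S'}]\le C^{2m}p_0^{-2}\,\mathbb P[S\text{ or }S'\text{ is marked}].$$
The prefactor is at most $\exp(\varepsilon^{-C})$. Summing over $\mathcal E$ proves the proposition. ∎

## 6 Proofs of Theorems 1.1 and 1.2

We first show that expected distances at two large times are nearly proportional. We then deduce almost sure convergence, and finally treat geodesics.

**Proposition 6.1.** *For all large $s$ and all $r\ge0$, there is $b(s,r)\in[c,C]$ such that*
$$\big|\mu_{T+r}^{\mathcal T}-b(s,r)\,\mu_T^{\mathcal T}\big|\le(\log s)^{-c}\big(\mu_T^{\mathcal T}+1\big)$$
*for all $T\in[2s,s^3]$, all tilings $\mathcal T$ of $\mathbb I$ of depth at most $s^3$, and all pairs of points.*

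### 6.1 Improving the comparison constants

Write $\mathcal H(s,s',b,h)$ for the statement
$$\mu_{s'}^{\mathcal T}\le b\,\mu_s^{\mathcal T}+h^2\quad\text{for all tilings $\mathcal T$ of $\mathbb I$ of depth at most }h .$$
By (4.4), there is a constant $K\ge1$ such that $\mathcal H(s,s',K,h)$ holds for all $s,s'$ and all large $h$.

**Lemma 6.2.** *Let $h$ be large and $0<b\le K$, and assume $\mathcal H(s,s',b,C_1h)$.*

*(a) If $t\le h$ and $h(\mathcal T)\le h$, then $\mu_{t+s'}^{\mathcal T}\le b\,\mu_{t+s}^{\mathcal T}+Ch^2e^{-\theta t}$.*

*(b) Let $\varepsilon$ be small, let $u,\nu$ be as in Proposition 5.1, and put $\kappa=\exp(-\varepsilon^{-2C_3})$. Suppose that $h\ge\kappa^{-2}$, $e^{\theta v}\ge h^3$, $w:=u+v\le h$, and*
$$\nu(v+s')+2\varepsilon\le b\big(\nu(v+s)-\varepsilon\big).\tag{6.1}$$
*Then $\mathcal H(w+s,\,w+s',\,b-\kappa,\,h)$ holds.*

*Proof.* (a) Use the identity in (4.4), and apply the assumption to $\mathcal T_t$ when its depth is at most $C_1h$. By Lemma 2.1(b), (2.2) and Cauchy–Schwarz, the complementary event contributes at most
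$$CD^{\mathcal T}2^{-2dh}\le C2^{-dh}\le Ce^{-\theta t}.$$

(b) Fix $\mathcal T$ of depth at most $h$ and points $x,y$. Put $\mathcal T'=\mathcal T_w$.

*Step 1: Expected distances are bounded by actual ones.* Let $\mathcal A$ be the event that $h(\mathcal T')\le C_1h$ and that, for $r\in\{s,s'\}$ and all points $a,a'$,
$$\mu_r^{\mathcal T'}(a,a')\le(1+h^{-1})\,e^{-\theta r}D_{w+r}^{\mathcal T}(a,a')+Ch^2.\tag{6.2}$$
We claim that $\mathbb P[\mathcal A^c]\le2\cdot2^{-4dh}$ if $C$ is large.

Condition on a value of $\mathcal T'$ of depth at most $C_1h$. Let $Y$ be the distance between two cells $A,B$ of $\mathcal T'$ after a further time $r$. Apply (2.4) with $\lambda=ce^{-\theta r}/h$, where $c$ is chosen so that $\lambda\Sigma(r)\le1/h$. Markov's inequality gives
$$\mathbb P\big[Y\le(1+h^{-1})^{-1}\mathbb EY-zh^2e^{\theta r}\big]\le e^{-czh}.$$
For a large constant $z$, this beats a union bound over the at most $2^{2dC_1h}$ pairs of cells. The distance between $a\in A$ and $a'\in B$ lies between $Y$ and $Y+X_r^A+X_r^B$. This proves the claim.

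*Step 2: Summing along the geodesic.* Apply Proposition 5.1 with $(v+s,v+s')$ in place of $(s,s')$. The subchains in the $Z$ marked cells are disjoint, and they cut the rest of $\pi$ into $Z+1$ pieces. Counting the end cells of the subchains twice, all these lengths add up to $D_{w+s}^{\mathcal T}(x,y)+2Z$.

Work on $\mathcal A$. For one of the $Z+1$ pieces, of length $n$, the assumption $\mathcal H$ and (6.2) bound the $\mu_{s'}^{\mathcal T'}$-distance between its endpoints by
$$(1+h^{-1})\,be^{-\theta s}n+Ch^2 .$$
For a subchain of length $n$ in a marked cell, use (6.2) with $r=s'$, then (6.1) and $\varepsilon M\ge1$. This gives the better bound
$$(1+h^{-1})\big(be^{-\theta s}n-e^{\theta v}\big)+Ch^2 .$$
Since $e^{\theta v}\ge h^3$, the triangle inequality yields
$$\mu_{s'}^{\mathcal T'}(x,y)+\tfrac12e^{\theta v}Z\le(1+h^{-1})\,be^{-\theta s}D_{w+s}^{\mathcal T}(x,y)+Ch^2 .$$

The left side has $L^2$ norm at most $Ce^{\theta w}2^{dh}$, so its expectation on $\mathcal A^c$ is at most $Ce^{\theta w}$. Take expectations and multiply by $e^{-\theta w}$:
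$$\mu_{w+s'}^{\mathcal T}(x,y)\le(1+h^{-1})\,b\,\mu_{w+s}^{\mathcal T}(x,y)-\tfrac12e^{-\theta u}\,\mathbb EZ+C .$$
For small $\varepsilon$, Proposition 5.1 and (4.4) give $\frac12e^{-\theta u}\mathbb EZ\ge2\kappa\,\mu_{w+s}^{\mathcal T}(x,y)-Ch$. Since $b/h\le\kappa$, the claim follows. ∎

*Proof of Proposition 6.1.* Choose $\varepsilon$ so that $\kappa=s^{-1/4}$. Then $\varepsilon$ is a constant times a negative power of $\log s$. Let
$$n=\lceil2K/\kappa\rceil,\qquad h_j=C_1^{\,n+1-j}s^3,\qquad e^{\theta v}=h_0^3,\qquad w=u+v .$$
Then $w\le Cs^{1/4}$ and $nw\le s$. Put $s_j=s-(n-j)w$. We construct $b_j,b'_j$ for $0\le j\le n$ such that
$$\mathcal H(s_j,s_j+r,b_j,h_j)\quad\text{and}\quad\mathcal H(s_j+r,s_j,b'_j,h_j)$$
both hold, starting from $b_0=b'_0=K$.

Lemma 6.2(a) always allows us to keep a constant unchanged from step $j$ to step $j+1$. Put $\chi=\nu(v+s_j+r)/\nu(v+s_j)$, which lies in $[c,C]$. If (6.1) fails for both statements, then $b_j\le\chi+C\varepsilon$ and $b'_j\le\chi^{-1}+C\varepsilon$. In that case $b_jb'_j\le1+C_5\varepsilon$ for a constant $C_5$.

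So as long as $b_jb'_j>1+C_5\varepsilon$, Lemma 6.2(b) lets us lower one of the constants by $\kappa$. Once this inequality fails, we keep both unchanged. The constants stay in $[1/(2K),K]$, so it fails within $n$ steps. Thus $b_nb'_n\le1+C_5\varepsilon$.

Finally, apply Lemma 6.2(a) to both statements, with $h=s^3$ and $t=T-s\ge s$. The additive errors are at most $Cs^6e^{-\theta s}$. This proves the proposition with $b(s,r)=b_n$. ∎

### 6.2 Convergence of the distances

*Proof of Theorem 1.1.*

*Step 1: Expected distances converge.* The function $\varphi(t)=\log(e^{-\theta t}a(t))$ is bounded by Proposition 4.2. Proposition 6.1 with $\mathcal T=\{\mathbb I\}$ gives
$$\varphi(T+r)-\varphi(T)=\log b(s,r)+O\big((\log s)^{-c}\big),\qquad T\in[2s,s^3],\ r\ge0.\tag{6.3}$$
Subtract two instances of (6.3), with times $T$ and $T'$, and average over $r\in[0,R]$. The average of $\varphi(T+r)-\varphi(T'+r)$ tends to zero as $R\to\infty$. So $\varphi$ oscillates by at most $C(\log s)^{-c}$ on $[2s,s^3]$.

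For $s=2^{2^j}$ these intervals overlap and the oscillations are summable in $j$. Hence $\varphi$ converges, and (6.3) shows that $b(s,r)\to1$ uniformly in $r$. By Proposition 6.1, $\mu_\infty^{\mathcal T}=\lim_T\mu_T^{\mathcal T}$ exists for every tiling of $\mathbb I$, and as $T\to\infty$,
$$|\mu_\infty^{\mathcal T}-\mu_T^{\mathcal T}|\le o(1)\,(\mu_T^{\mathcal T}+1)\quad\text{uniformly over }h(\mathcal T)\le(T/2)^3.\tag{6.4}$$

*Step 2: Convergence for fixed points.* Write $\bar D_t=e^{-\theta t}D_t$ and fix $x,y$. By (4.4),
$$\mathcal M_t=e^{-\theta t}\mu_\infty^{G_t}(x,y)$$
is a martingale bounded in $L^2$. Let $D(x,y)$ be its limit.

We have $\mathbb E[\bar D_{2t}(x,y)\mid\mathcal F_t]=e^{-\theta t}\mu_t^{G_t}(x,y)$. By (2.3), this differs from $\bar D_{2t}(x,y)$ by at most $Ce^{-\theta t/2}$ in $L^2$. Along $t=\sqrt j$, Borel–Cantelli shows that this difference tends to zero and that $h(G_t)\le C_1t$ eventually. By (6.4), $\bar D_{2t}(x,y)\to D(x,y)$ almost surely along this sequence.

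Since $D_t$ increases with $t$ and the gaps of the sequence tend to zero, the convergence holds along all times. It also holds in $L^1$.

*Step 3: Uniform convergence.* By Step 2 and (3.1), $D$ has a continuous version, and $\mathbb E\sup|\bar D_t-D|\to0$. Let $\omega_\infty(\rho)=\max_{|x-y|\le\rho}D(x,y)$. Since $\mathcal M_t=\mathbb E[D(x,y)\mid\mathcal F_t]$, the lower bound in (4.4) gives
$$e^{-\theta t}\omega_t(\rho)\le C\,\mathbb E[\omega_\infty(\rho)\mid\mathcal F_t]+C_0e^{-\theta t}h(G_t).$$
The right side tends almost surely to $C\omega_\infty(\rho)$. Together with convergence at rational points, this shows that $\bar D_t\to D$ uniformly, almost surely.

The limit $D$ is a continuous pseudo-metric. Since $D_t\ge D_t^{\mathcal U}$ on $\mathbb I$, Proposition 3.1 shows that it is almost surely positive off the diagonal. By compactness it induces the Euclidean topology. The middle cells of geodesics in $G_t$ provide midpoints for $D$ in the limit, so $D$ is geodesic.

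*Step 4: Discrete time.* At the time of the $n$th split there are $1+\beta n$ cells. Since $e^{-\beta t}N_t\to W$, the convergence in the theorem holds with
$$\alpha=\theta/\beta,\qquad\mathsf d=(\beta/W)^\alpha D .$$

It remains to show that $\mathsf d(x,y)$ is not constant for $x\neq y$. Two children of $\mathbb I$ suffice to join $x$ and $y$. By refining a third child, we get tilings $\mathcal T$ with $D^{\mathcal T}(x,y)\le2$ and with an arbitrarily large number $m$ of cells.

The process reaches such a tiling with positive probability. Restart time at that moment. In the formula for $\mathsf d$, the variable $W$ becomes a sum of $m$ independent copies of $W$, while $D(x,y)$ has mean at most $C$ by (2.2). So the positive variable $\mathsf d(x,y)$ takes arbitrarily small values with positive probability. ∎

### 6.3 Convergence of geodesics

*Proof of Theorem 1.2.* Let $R\subset\mathbb I$ be a box made of cubes of some level $k$, and let $R^\circ$ be its interior relative to $\mathbb I$. Let $\mathcal B$ be the event that one $D$-geodesic from $x$ to $y$ meets $R^\circ$ and another avoids $R$. Distinct geodesics have distinct traces, and there are countably many boxes. So uniqueness follows once we show that $\mathbb P[\mathcal B]=0$.

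Add $r>0$ to the lifetimes of the level-$k$ cubes in $R$. The new law is absolutely continuous with respect to the old one, so the new limit $D^r$ and the corresponding event $\mathcal B^r$ are defined almost surely. For large $t$, the new tiling agrees with $G_t$ outside $R$ and with $G_{t-r}$ inside $R$.

Both limits are metrics and the convergence is uniform, so geodesic chains between nearby points stay near those points. It follows that $D^r\le D$, that $D^r=D$ locally outside $R$, and that $D^r=e^{-\theta r}D$ locally in $R^\circ$.

On $\mathcal B$, the geodesic meeting $R^\circ$ shows that $D^r(x,y)<D(x,y)$. On $\mathcal B^r$, the geodesic avoiding $R$ shows that $D(x,y)\le D^r(x,y)$. So $\mathbb P[\mathcal B\cap\mathcal B^r]=0$. Continuity of translations in $L^1$ gives $\mathbb P[\mathcal B\setminus\mathcal B^r]\to0$ as $r\downarrow0$. Hence $\mathbb P[\mathcal B]=0$.

A subsequential Hausdorff limit of geodesic chains is a connected set containing $x$ and $y$. By uniform convergence, each of its points $z$ satisfies $D(x,z)+D(z,y)=D(x,y)$, and so lies on the unique geodesic. A connected subset of an arc which contains both endpoints is the whole arc. ∎

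## 7 Open problems

Our proof identifies $\alpha$ only through subadditivity.

**Problem 7.1.** Compute $\alpha$ for $d=2$, or find the behavior of $\theta=(2^d-1)\alpha$ as $d\to\infty$.

The bound in Proposition 6.1 is only logarithmic, because the pattern of Section 5 is very rare.

**Problem 7.2.** Does $n^{-\alpha}\mathsf d_n$ converge at a polynomial rate in $n$?

The next question is the counterpart of one raised in [DGZ] for exponential metrics.

**Problem 7.3.** Do $\mathsf d$-geodesics started from a typical point share an initial segment? Does the answer change with the dimension?

## A Index of notation

- $\mathsf d_n$, $\mathsf d$, $\alpha$, $\beta$: discrete distance, its limit, the exponent, and $2^d-1$; Subsection 1.1.
- $\ell(S)$, $h(\mathcal T)$, $D^{\mathcal T}$: side, depth and chain distance; Subsection 2.1.
- $G_t$, $X_t$, $\Lambda$, $\omega_t$: continuous-time tiling, its diameter, the $L^p$ norm of the diameter, and the modulus of continuity; Subsection 2.2.
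- $k_i$, $\tau_i$: levels and last uses of the cells of a skeleton; Subsection 2.4.
- $\theta$, $\mu_s^{\mathcal T}$: growth rate and normalized expected distance; Subsection 4.2.
- $\mathcal P$, $\nu$: the pattern and the normalized cost of a street; Subsection 5.1.
- $\mathcal H(s,s',b,h)$: comparison of expected distances; Subsection 6.1.
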